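\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^{d}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title[Stable-like processes with singular jump measures]{Heat kernel estimates for stable-like processes with singular jump measures, and the Kakeya problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\nu$ be the L\'evy measure of a non-degenerate $\alpha$-stable law on $\Rd$, possibly non-symmetric and singular. We study the heat kernel of
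\begin{align*}
\cL f(x)&=\int\big[f(x+\sigma(x)h)-f(x)-\chi_\alpha(h)\,\sigma(x)h\cdot\nabla f(x)\big]n(x,h)\,\nu(\dd h)\\
&\qquad+\one_{\alpha>1}b(x)\cdot\nabla f(x),
\end{align*}
where $n$ and $\sigma$ are bounded, non-degenerate and H\"older continuous in $x$, and $b$ is bounded. For $\sigma\equiv I$ we prove explicit two-sided estimates for every $\nu$ that is not carried by a half-space, a condition which is necessary. For variable $\sigma$ the heat kernel can be unbounded, and we show that its critical integrability exponent is determined by the Nikodym maximal function. If $d>1+\alpha$, the kernel lies in $L^q$ for $1\le q<d/(d-1-\alpha)$, provided that $\alpha\ge(d-2)/(d+2)$ or that $\sigma$ is smooth and constant near infinity. This range is optimal. Its validity for all $\alpha$ and all H\"older continuous $\sigma$ is equivalent to the Kakeya maximal conjecture in $\Rd$.
\end{abstract}

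\maketitle

\section{Introduction}

Up to a shift, a stable law of index $\alpha\in(0,2)$ on $\Rd$ is determined by a finite measure $\mu$ on the unit sphere $\Sp$, called the spectral measure. The corresponding L\'evy measure is
\[
\nu(E)=\int_{\Sp}\int_0^\infty\one_E(r\omega)\,\frac{\dd r}{r^{1+\alpha}}\,\mu(\dd\omega).
\]
If $\mu$ is comparable to the surface measure, the density of the law decays like $|x|^{-d-\alpha}$. For singular $\mu$ the rate of decay depends on the direction. The basic example is the \emph{cylindrical} case $\mu=\sum_i(\delta_{e_i}+\delta_{-e_i})$, in which the coordinates are independent. Upper and lower bounds for anisotropic stable densities were obtained in \cite{PT,Hi,Wa,BS}, but they match only for special spectral measures or along special rays.

Stable-like processes arise when the jump measure depends on the position. Their heat kernels are well understood as long as the jump measure is comparable to an isotropic one. The symmetric case was settled by Chen and Kumagai \cite{CK}. For operators in non-divergence form with H\"older coefficients, sharp two-sided estimates are due to Chen and Zhang \cite{CZ} for even kernels, and to Jin \cite{Jin} for general kernels with a drift. Further extensions can be found in \cite{GS,CZ2}.

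Much less is known for singular $\mu$. In the cylindrical case there are two-sided estimates for diagonal systems of SDEs \cite{KR} and for symmetric Dirichlet forms \cite{KKK}. For other symmetric $\mu$, an isotropic upper bound was proved in \cite{BKS}, under the assumption that $\nu$ has dimension larger than $d-\alpha$. A new phenomenon appears when the directions of the jumps depend on the position too, as in the equation
\begin{equation}\label{sde}
\dd X_t=\sigma(X_{t-})\,\dd Z_t,\qquad Z\text{ a cylindrical $\alpha$-stable process},
\end{equation}
studied by Bass and Chen \cite{BC}. Such equations have densities \cite{DF,FJR,KKS}, but these may be unbounded \cite{KRS,KKS}. It has remained unclear how large they can be. The estimate in \cite{KRS} amounts to smoothing from $L^p$ to $L^\infty$ for $p>d/\alpha$, and \cite{KKS} contains sufficient conditions for boundedness.

We treat both situations, with no symmetry or regularity of $\mu$. Put $\chi_\alpha(h):=\one_{\alpha>1}+\one_{\alpha=1}\one_{\{|h|\le1\}}$ and
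\begin{equation}\label{L}
\begin{split}
\cL f(x)&:=\int\big[f(x+\sigma(x)h)-f(x)-\chi_\alpha(h)\,\sigma(x)h\cdot\nabla f(x)\big]n(x,h)\,\nu(\dd h)\\
&\qquad+\one_{\alpha>1}b(x)\cdot\nabla f(x),
\end{split}
\end{equation}
where $n:\Rd\times\Rd\to\R$, $\sigma:\Rd\to\R^{d\times d}$ and $b:\Rd\to\Rd$ are Borel functions.

\begin{assumption}\label{A}
The support of $\mu$ spans $\Rd$. There are $\kappa\ge1$ and $\theta\in(0,1)$ such that $\kappa^{-1}\le n\le\kappa$, the functions $\|\sigma\|$, $\|\sigma^{-1}\|$ and $|b|$ are bounded by $\kappa$, and
\[
|n(x,h)-n(y,h)|+\|\sigma(x)-\sigma(y)\|\le\kappa|x-y|^\theta,\qquad x,y,h\in\Rd.
\]
If $\alpha=1$, then moreover
\begin{equation}\label{cancel}
\int_{\Sp}n(x,r\omega)\,\omega\,\mu(\dd\omega)=0,\qquad x\in\Rd,\ r>0.
\end{equation}
\end{assumption}

Under this assumption the martingale problem for $\cL$ is well posed, and its solution $(X,(\bP^x))$ has a transition density $l(t,x,y)$. This is known in many cases (see \cite{BC,KKS}) and is proved in Section 4.

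Our first result concerns fixed jump directions, that is, $\sigma\equiv I$. We place the one-dimensional stable profile on each ray, and convolve $d$ times:
\begin{equation}\label{rho}
\begin{split}
\pi_t(E)&:=\int_{\Sp}\int_0^\infty\one_E(r\omega)\,\frac{t\,\dd r}{(t^{1/\alpha}+r)^{1+\alpha}}\,\mu(\dd\omega),\\
\varrho_t(x)&:=t^{-d/\alpha}\,\pi_t^{*d}\big(B_{t^{1/\alpha}}(x)\big).
\end{split}
\end{equation}
Here $B_r(x)$ is the open ball with center $x$ and radius $r$. We need the condition
\begin{equation}\label{P}
\text{the support of $\mu$ is not contained in a closed hemisphere.}\tag{P}
\end{equation}

\begin{thm}\label{T1}
Suppose that Assumption \ref{A} and \eqref{P} hold and that $\sigma\equiv I$. Then $l$ can be chosen jointly continuous, and for every $T>0$ there is $C_1=C_1(d,\alpha,\mu,\kappa,\theta,T)$ such that
\[
C_1^{-1}\varrho_t(y-x)\le l(t,x,y)\le C_1\varrho_t(y-x),\qquad x,y\in\Rd,\ 0<t\le T.
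\]
If $\alpha>1$, then also $|\nabla_xl(t,x,y)|\le C_1t^{-1/\alpha}\varrho_t(y-x)$ in the same range.
\end{thm}

\begin{rem}
(i) For the surface measure, $\varrho_1(x)\asymp(1+|x|)^{-d-\alpha}$, and we recover the theorem of \cite{Jin}. In the cylindrical case $\varrho_1(x)\asymp\prod_i(1+|x_i|)^{-1-\alpha}$. If $d=2$ and $\mu$ has three atoms $\omega_1,\omega_2,\omega_3$ at equal angles, then $\varrho_1(a\omega_i+a'\omega_j)\asymp((1+a)(1+a'))^{-1-\alpha}$ for $a,a'\ge0$ and $i\ne j$.

(ii) It was conjectured in \cite{KKK}, for symmetric Dirichlet forms, that comparable jump measures give comparable heat kernels. Theorem \ref{T1} proves the counterpart for non-symmetric operators in non-divergence form.

(iii) Condition \eqref{P} is necessary for such a comparison. If $\alpha\neq1$ and $\omega\cdot e\ge0$ on the support of $\mu$, the stable process $Z$ with L\'evy measure $\nu$ satisfies $\bE\exp(-se\cdot Z_t)=\exp(cts^\alpha)$ for all $s>0$, with $c\ne0$. So the heat kernels for $n\equiv1$ and $n\equiv2$ are not comparable. If $\alpha=1$, then \eqref{P} follows from Assumption \ref{A}.
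\end{rem}

For variable $\sigma$, the size of $l$ turns out to be a question about overlapping tubes. Let $T_\delta(x,e)$ be the $\delta$-neighborhood of the unit segment with midpoint $x$ and direction $e$. The Nikodym maximal function is
\[
\cN_\delta f(x):=\sup_{e\in\Sp}\frac1{|T_\delta(x,e)|}\int_{T_\delta(x,e)}|f(y)|\,\dd y,\qquad0<\delta\le1.
\]
For $1\le p<\infty$, let $\lambda(p)$ be the infimum of all $\lambda\ge0$ for which $\|\cN_\delta f\|_p\le C\delta^{-\lambda}\|f\|_p$ holds with $C$ independent of $f$ and $\delta$. We write $p'$ for the conjugate exponent.

\begin{thm}\label{T2}
Let $d\ge2$ and $1\le p<\infty$.

\emph{(i)} If $\lambda(p)<\alpha$ and Assumption \ref{A} holds, there is $C_2=C_2(d,\alpha,\mu,\kappa,\theta,p)$ such that
\begin{equation}\label{Lp}
\|l(t,x,\cdot)\|_{p'}\le C_2\,(t\wedge1)^{-d/(\alpha p)},\qquad t>0,\ x\in\Rd.
\end{equation}

\emph{(ii)} If $\lambda(p)>\alpha$, there is a matrix field $\sigma$ as in Assumption \ref{A}, equal to $I$ outside a compact set, such that the heat kernel of \eqref{sde} satisfies $l(t,0,\cdot)\notin L^{p'}(\Rd)$ for every $t>0$.
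\end{thm}

The Nikodym maximal conjecture states that $\lambda(d)=0$. By interpolation, this is the same as
\begin{equation}\label{nik}
\lambda(p)=d/p-1
\end{equation}
for all $1\le p\le d$. Tao \cite{Tao} proved that it is equivalent to the Kakeya maximal conjecture in the same dimension. By theorems of C\'ordoba \cite{Co} for $d=2$ and of Wolff \cite{Wo} for $d\ge3$, the identity \eqref{nik} holds for $1\le p\le(d+2)/2$. This leads to an explicit threshold.

\begin{thm}\label{T3}
Let $d\ge2$.

\emph{(i)} Under Assumption \ref{A}, the estimate \eqref{Lp} holds for every $p\in[1,\infty)$ with $p>d/(1+\alpha)$ in each of the following cases:
\begin{itemize}
\item $\alpha\ge(d-2)/(d+2)$, in particular if $d=2$ or $\alpha\ge1$;
\item $\sigma$ is $C^\infty$ and constant outside a compact set \emph{(}then $C_2$ depends on $\sigma$\emph{)}.
\end{itemize}

\emph{(ii)} If $d>1+\alpha$, there is a smooth invertible $\sigma$, equal to $I$ outside a compact set, such that the heat kernel of \eqref{sde} satisfies $l(t,0,\cdot)\notin L_{\mathrm{loc}}^{d/(d-1-\alpha)}$ for every $t>0$.

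\emph{(iii)} The following statements are equivalent.
\begin{itemize}
\item[(a)] The Nikodym \emph{(}equivalently, Kakeya\emph{)} maximal conjecture holds in $\Rd$.
\item[(b)] For every $\alpha\in(0,2)$, Assumption \ref{A} implies \eqref{Lp} for all $p\in[1,\infty)$ with $p>d/(1+\alpha)$.
\item[(c)] For every $\alpha\in(0,2)$ and every $\sigma$ as in Assumption \ref{A}, the heat kernel of \eqref{sde} satisfies $l(1,0,\cdot)\in L^{d/(d-1)}(\Rd)$.
\end{itemize}
\end{thm}

Thus we do not prove the explicit threshold for H\"older continuous $\sigma$ when $\alpha<(d-2)/(d+2)$. Theorem \ref{T2} yields it for each such $\alpha$ as soon as \eqref{nik} is available at $p=d/(1+\alpha)$.

Like \cite{CZ,Jin}, we use Levi's parametrix, and there are two obstacles. The method requires a majorant that is stable under convolution with the large jumps, and no isotropic function is sharp for singular $\nu$. We show that $\varrho_t$ is such a majorant. The reason is that any $d+1$ jumps are linearly dependent, and sliding their lengths along the dependence makes one of them small at a bounded cost (Lemma \ref{reduce}). The second obstacle is that for variable $\sigma$ the lines along which the process jumps can pile up. The large jumps then contribute averages over tubes whose direction depends on the point, and these are controlled by $\cN_\delta$. Conversely, any configuration of tubes can be flattened and built into a H\"older continuous $\sigma$.

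Several tools are borrowed. Cutting off the parametrix at a scale slightly larger than $t^{1/\alpha}$ is an idea of \cite{KKS}, where the L\'evy measure is truncated instead of the kernel. The identification of the parametrix series follows Bass and Perkins \cite{BP}. The Jacobian argument for smooth $\sigma$ is modeled on \cite{KaRo}, and the random translations in Section 6 go back to \cite{St}; see also \cite{Bo}.

Section 2 collects preliminaries, and Section 3 deals with L\'evy processes. The transition density is constructed in Section 4. Theorem \ref{T1} is proved in Section 5, and Theorems \ref{T2} and \ref{T3} in Section 6.

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for $A\lesssim B\lesssim A$. Unless stated otherwise, these constants and the positive constants $c,C$ depend only on $d,\alpha,\mu,\kappa,\theta$ and on exponents fixed in the argument. They may change from line to line.

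\section{Preliminaries}

\subsection{Notation}

We write $B_r:=B_r(0)$ and $x=(x_1,x')\in\R\times\R^{d-1}$. The restriction of $\nu$ to $\{|h|>r\}$ is denoted by $\nu_{>r}$. For $f\ge0$ and $\rho>0$ put
\[
f_{[\rho]}(x):=\inf_{B_\rho(x)}f,
\]
which is an upper semicontinuous function. A kernel $K(x,y)$ and its integral operator are denoted by the same letter, and $\|K\|_{p\to q}$ is the norm from $L^p$ to $L^q$. For $q=\infty$ we take the supremum over all $x$.

A solution to the martingale problem for $\cL$ is a law on the space of c\`adl\`ag paths under which $f(X_t)-\int_0^t\cL f(X_s)\dd s$ is a martingale for each $f\in C_b^2(\Rd)$. Assumption \ref{A} is in force from now on.

\subsection{Change of the compensator}

For $r>0$ let
\[
a_r(x):=\int\big(\one_{\{|h|\le r\}}-\chi_\alpha(h)\big)\,h\,n(x,h)\,\nu(\dd h).
\]
This vanishes for $\alpha=1$ by \eqref{cancel}. In all cases
\begin{equation}\label{ar}
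|a_r(x)|\lesssim r^{1-\alpha},\qquad|a_r(x)-a_r(y)|\lesssim r^{1-\alpha}|x-y|^\theta.
\end{equation}
In \eqref{L} we may replace $\chi_\alpha(h)$ by $\one_{\{|h|\le r\}}$, provided that we add the term $\sigma(x)a_r(x)\cdot\nabla f(x)$.

\subsection{Exit times and large jumps}

Take $\phi\in C_b^2$ with $0\le\phi\le1$, $\phi(0)=0$ and $\phi=1$ outside $B_1$. By \eqref{ar} with $r=\rho$,
\begin{equation}\label{bump}
\big\|\cL\big[\phi((\cdot-x)/\rho)\big]\big\|_\infty\lesssim\rho^{-\alpha}+\one_{\alpha>1}\rho^{-1},\qquad\rho>0.
\end{equation}
Let $\tau_B$ be the exit time from $B$. Optional stopping gives $c_0\in(0,1)$ such that every solution started from $x$ satisfies
\begin{equation}\label{exit}
\bP^x\big(\tau_{B_\rho(x)}\le c_0\rho^\alpha\big)\le\tfrac12,\qquad0<\rho\le1.
\end{equation}

\begin{lem}\label{jump}
Let $(\bP^x)$ be a strong Markov family of solutions, $0<\rho\le1$ and $t=c_0\rho^\alpha$. For every Borel function $f\ge0$ we have $\bE^xf(X_t)\ge\frac12f_{[\rho]}(x)$ and
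\[
\bE^xf(X_t)\ge\frac t{4\kappa}\inf_{z\in B_\rho(x)}\int_{|h|>2\kappa\rho}f_{[\rho]}(z+\sigma(z)h)\,\nu(\dd h).
\]
\end{lem}

\begin{proof}
By \eqref{exit}, $\bE^xf(X_s)\ge\frac12f_{[\rho]}(x)$ for all $s\le t$ and all $x$. Let $\tau:=\tau_{B_\rho(x)}$. A jump longer than $2\rho$ at a time $s\le\tau$ forces $s=\tau$. Hence, by the strong Markov property,
\[
2\,\bE^xf(X_t)\ge\bE^x\big[f_{[\rho]}(X_\tau);\tau\le t\big]\ge\bE^x\sum_{s\le t\wedge\tau}f_{[\rho]}(X_s)\one_{\{|\Delta X_s|>2\rho\}}.
\]
The compensator of the jumps of $X$ is the image of $n(X_{s-},h)\nu(\dd h)\dd s$ under $h\mapsto\sigma(X_{s-})h$; see \cite[Theorem II.2.42]{JS}. It remains to use $n\ge\kappa^{-1}$, $|\sigma h|\ge|h|/\kappa$ and $\bE^x[t\wedge\tau]\ge t/2$.
\end{proof}

\subsection{Two bounds for the Nikodym exponent}

By Jensen's inequality we have $(\cN_\delta f)^s\le\cN_\delta(|f|^s)$ for $s\ge1$. Also $\cN_\delta f\lesssim\delta^{1-d}|f|*\one_{B_2}$. Therefore
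\begin{equation}\label{lam}
\lambda(p)\le\frac{d-1}p,\qquad\lambda(p)\le\frac{p_0}p\,\lambda(p_0),\qquad1\le p_0\le p<\infty.
\end{equation}

\section{L\'evy processes with arbitrary spectral measure}

If \eqref{P} fails, we define $\pi_t$ and $\varrho_t$ by \eqref{rho} with $\mu$ replaced by the sum of $\mu$ and its reflection in the origin. This measure satisfies \eqref{P}. With this convention, all upper bounds in Sections 3 and 4 hold under Assumption \ref{A} alone. We write $\pi:=\pi_1$ and note that $\varrho_t(x)=t^{-d/\alpha}\varrho_1(t^{-1/\alpha}x)$.

\begin{lem}\label{reduce}
For every $\eta>0$ there is $C=C(d,\alpha,\eta)$ such that, as measures,
\[
\pi^{*(d+1)}\le C\,\big(\one_{\{|h|\le\eta\}}\pi\big)*\pi^{*d}.
\]
\end{lem}

\begin{proof}
Put $\phi(s):=(1+s)^{-1-\alpha}$, and $W(r):=\prod_{i=0}^d\phi(r_i)$ for $r\in O:=[0,\infty)^{d+1}$. We claim that for all $\omega_0,\dots,\omega_d\in\Sp$ and all Borel $f\ge0$,
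\begin{equation}\label{fibre}
\int_Of\Big(\sum_ir_i\omega_i\Big)W(r)\,\dd r\le C\int_Of\Big(\sum_ir_i\omega_i\Big)\one_{\{\min_ir_i\le\eta\}}W(r)\,\dd r
\end{equation}
with $C=C(d,\alpha,\eta)$. The lemma follows by integrating over the $\omega_i$ and using the symmetry in the indices.

Choose $u\in\R^{d+1}\setminus\{0\}$ with $\sum_iu_i\omega_i=0$. The map $r\mapsto\sum_ir_i\omega_i$ is constant on lines parallel to $u$. By Fubini's theorem, it suffices to prove \eqref{fibre} with $f\equiv1$ on each such line that meets the interior of $O$.

The line intersects $O$ in a half-line or a segment. In the second case we cut the segment at its midpoint. After replacing $u$ by $-u$ if necessary, each piece has the form $\{r+su:0\le s<L\}$ with $L\le\infty$, where
\[
r_j=0<u_j\ \text{ for some }j,\qquad r+su\in O\ \text{ for }0\le s<2L.
\]
If $u_i<0$, the second property gives $r_i/2\le r_i+su_i\le r_i$ for $s<L$. So on the piece, up to a factor $2^{d(1+\alpha)}$, the function $W(r+su)$ equals $\phi(su_j)D(s)$, where
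\[
D(s):=\prod_{i:\,u_i<0}\phi(r_i)\prod_{i\ne j:\,u_i\ge0}\phi(r_i+su_i)
\]
is non-increasing. Let $s_0:=\eta/u_j$. The indicator in \eqref{fibre} equals $1$ for $s\le s_0$, so there is nothing to prove if $L\le s_0$. Otherwise
\[
\int_{s_0}^L\phi(su_j)D(s)\,\dd s\le\frac{D(s_0)}{u_j}\int_\eta^\infty\phi\le\frac{\int_\eta^\infty\phi}{\int_0^\eta\phi}\int_0^{s_0}\phi(su_j)D(s)\,\dd s.
\]
This proves \eqref{fibre}.
\end{proof}

\begin{lem}\label{prop-rho}
Let $t>0$ and $M\ge1$.

\emph{(i)} $\varrho_t(x+z)\le C_M\varrho_t(x)$ if $|z|\le Mt^{1/\alpha}$. Moreover, $\varrho_1(x)\ge ce^{-C|x|}$, and $\varrho_s\asymp\varrho_t$ for $t/2\le s\le t$.

\emph{(ii)} $\pi_t*\varrho_t\lesssim\varrho_t$ and $\nu_{>t^{1/\alpha}/M}*\varrho_t\le C_Mt^{-1}\varrho_t$.

\emph{(iii)} For $0\le\beta<\alpha$, the function $(1+|x|)^\beta\varrho_1(x)$ is bounded and integrable.

\emph{(iv)} For $0<s\le t$,
\[
\varrho_s*\varrho_t\lesssim\varrho_t,\qquad\big(\one_{\{|x|>(d+1)t^{1/\alpha}\}}\varrho_s\big)*\varrho_t\lesssim\frac st\,\varrho_t.
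\]
\end{lem}

\begin{proof}
By scaling we may take $t=1$. By \eqref{P} and Carath\'eodory's theorem, every point of $\Rd$ is a sum of $d$ points in the support of $\pi$. So $\pi^{*d}$ has full support, and $\inf_{|z|\le M}\pi^{*d}(B_{\eta/2}(z))>0$ for each $\eta>0$. Applying Lemma \ref{reduce} $d$ times with radius $\eta/(2d)$, we get
\begin{equation}\label{doubling}
\pi^{*d}(B_M(x))\le C_{M,\eta}\,\pi^{*2d}(B_{\eta/2}(x))\le C_{M,\eta}'\,\pi^{*d}(B_\eta(x)),\qquad x\in\Rd.
\end{equation}
This gives the first claim in (i). Iterating it and using $\varrho_1(0)>0$ gives the second. The third follows from \eqref{doubling} and $\pi_s\asymp\pi$.

For (ii), Lemma \ref{reduce} and \eqref{doubling} give
\[
\pi*\varrho_1(x)=\pi^{*(d+1)}(B_1(x))\lesssim\pi^{*d}(B_2(x))\lesssim\varrho_1(x),
\]
and $\nu_{>1/M}\le C_M\pi$. Part (iii) holds because $\pi^{*d}$ has a finite moment of order $\beta$.

For (iv), write $\pi_s=\pi'+\pi''$, where $\pi'$ is the restriction to $\{|h|\le1\}$. Then $\pi'*\varrho_1\lesssim\varrho_1$ by (i). Since $\pi''\lesssim s\pi$, we have $\pi''*\varrho_1\lesssim s\varrho_1$ by (ii). Now expand
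\[
\varrho_s=(\pi'+\pi'')^{*d}*\big(s^{-d/\alpha}\one_{B_{s^{1/\alpha}}}\big).
\]
The last factor is treated like $\pi'$. The only term without a factor $\pi''$ is supported in $\{|x|\le d+1\}$. Both claims follow.
\end{proof}

Let $m:\Rd\to[\kappa^{-1},\kappa]$ be a Borel function, which satisfies \eqref{cancel} in place of $n(x,\cdot)$ if $\alpha=1$. Consider the L\'evy process with characteristic exponent
\[
\psi(\xi):=\int\big(1-e^{i\xi\cdot h}+i\chi_\alpha(h)\,\xi\cdot h\big)m(h)\,\nu(\dd h).
\]
Compensating at the radius $1/|\xi|$ shows that $|\psi(\xi)|\lesssim|\xi|^\alpha$. Since the support of $\mu$ spans $\Rd$,
\begin{equation}\label{nondeg}
\Re\psi(\xi)\gtrsim\int_{|h|\le1/|\xi|}(1-\cos\xi\cdot h)\,\nu(\dd h)\gtrsim|\xi|^\alpha.
\end{equation}
So the process has smooth densities $g_t$.

\begin{prop}\label{levy}
We have $|\nabla^jg_t|\lesssim t^{-j/\alpha}\varrho_t$ for $j=0,1,2$. If \eqref{P} holds, then $g_t\asymp\varrho_t$. The constants depend only on $d,\alpha,\mu,\kappa$.
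\end{prop}

\begin{proof}
The function $t^{d/\alpha}g_t(t^{1/\alpha}\cdot)$ is the density at time $1$ for $m(t^{1/\alpha}\cdot)$. So we may take $t=1$, and \eqref{cancel} is not needed after this reduction.

We have $g_1=g^0*\Pi$, where $\Pi$ is the compound Poisson law with intensity $m\nu_{>1}$, and $g^0$ has the entire characteristic exponent
\[
\psi^0(\xi)=\int_{|h|\le1}\big(1-e^{i\xi\cdot h}+i\xi\cdot h\big)m(h)\,\nu(\dd h)-ia\cdot\xi,\qquad|a|\lesssim1.
\]
For $\xi,\zeta\in\Rd$ with $|\zeta|\le M$, the second inequality in \eqref{nondeg} gives
\[
\Re\psi^0(\xi-i\zeta)\ge\int_{|h|\le1}e^{\zeta\cdot h}(1-\cos\xi\cdot h)\,m(h)\,\nu(\dd h)-C_M\ge c_M|\xi|^\alpha-C_M'.
\]
Shifting the contour in the inversion formula yields $|\nabla^jg^0(x)|\le C_Me^{-M|x|}$ for every $M$. Hence $|\nabla^jg^0|\lesssim\varrho_1$ by Lemma \ref{prop-rho}(i). By Lemma \ref{prop-rho}(ii), $\varrho_1*\Pi\le\sum_k(C^k/k!)\varrho_1$. This proves the upper bounds.

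Now assume \eqref{P}. Then $\pi\le\nu$, so $m\nu=\tilde m\nu+(2\kappa)^{-1}\pi$ with $(2\kappa)^{-1}\le\tilde m\le\kappa$. Thus $g_1$ is the convolution of the compound Poisson law with intensity $(2\kappa)^{-1}\pi$ and a bounded shift $\tilde g$ of the density for $\tilde m$. By the first part, $\tilde g+|\nabla\tilde g|\lesssim\varrho_1$. Since $\int\tilde g=1$, it follows that $\tilde g\ge c$ on some ball $B_c(z)$ with $|z|\le C$. By \eqref{doubling},
\[
g_1(x)\gtrsim\tilde g*\pi^{*d}(x)\gtrsim\pi^{*d}(B_c(x-z))\gtrsim\varrho_1(x).\qedhere
\]
\end{proof}

\section{Construction of the transition density}

Let $\psi^y$ and $g_t^y$ be the exponent and the densities from Section 3 for $m=n(y,\cdot)$. By \eqref{ar}, $|\psi^x(\xi)-\psi^y(\xi)|\lesssim|x-y|^\theta|\xi|^\alpha$. Fourier inversion shows that $g_t^y(w)$ and its derivatives in $(t,w)$ are continuous in $(t,w,y)$, and that
\begin{equation}\label{gy}
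\|g_t^x-g_t^y\|_\infty\lesssim|x-y|^\theta t^{-d/\alpha}.
\end{equation}

Fix $\gamma$ with $(d+1)/(d+1+\theta)<\gamma<1$. Then $\gamma(1+\theta)>1$. For $0<t\le1$ we use the radii
\[
r:=t^{1/\alpha},\qquad R:=r^\gamma\ge r,\qquad R_0:=R/(2\kappa^2).
\]
Fix $\beta\in(0,\alpha)$ so small that $\beta(1-\gamma)\le\gamma(1+\theta)-1$ and, if $\alpha>1$, also $\beta(1-\gamma)\le\alpha-1$. Put $\varepsilon:=\beta(1-\gamma)/\alpha$. Then
\begin{equation}\label{eps}
(r/R)^\beta=t^\varepsilon,\qquad R^\theta\le R^{1+\theta}/r\le t^\varepsilon,\qquad\one_{\alpha>1}r^{-1}\le t^{\varepsilon-1},\qquad R^{-\alpha}\le t^{\varepsilon-1}.
\end{equation}
Take $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$. Our parametrix is
\[
Q_t(x,y):=\frac{G_t^y(w)}{|\det\sigma(y)|},\qquad G_t^y(w):=\zeta(w/R)\,g_t^y(w),
\]
where $w=w(x,y):=\sigma(y)^{-1}(y-x)$. By Proposition \ref{levy},
\begin{equation}\label{G}
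|\nabla^jG_t^y(w)|\lesssim r^{-j}\varrho_t(w)\one_{\{|w|\le2R\}},\qquad j=0,1,2.
\end{equation}

\begin{lem}\label{schur}
\emph{(i)} Let $k\ge0$ satisfy $k(z+z')\lesssim k(z)$ for $|z'|\le r$. Then the kernel $K(x,y):=k(w)\one_{\{|w|\le3\kappa R\}}$ satisfies $\|K\|_{p\to p}\lesssim\|k\|_1$ for $1\le p\le\infty$. In particular,
\begin{equation}\label{Qnorm}
\|Q_t\|_{p\to p}\lesssim1,\qquad\|Q_t\|_{p\to\infty}\lesssim t^{-d/(\alpha p)}.
\end{equation}

\emph{(ii)} For $f\in C_c^\infty(\Rd)$, $Q_tf\to f$ uniformly as $t\to0$.
\end{lem}

\begin{proof}
(i) A linear change of variables gives $\int K\,\dd x\lesssim\|k\|_1$. Put $\tilde w:=\sigma(x)^{-1}(y-x)$. Where $K\ne0$ we have $|w-\tilde w|\lesssim R^{1+\theta}\le r$, so $K(x,y)\lesssim k(\tilde w)$. Hence $\int K\,\dd y\lesssim\|k\|_1$ too, and Schur's test applies. The second bound in \eqref{Qnorm} follows from $Q_t\lesssim r^{-d}$ and H\"older's inequality.

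(ii) As $Q_t(x,\cdot)$ vanishes outside $B_{2\kappa R}(x)$, it suffices to show that $\int Q_t(x,y)\dd y\to1$ uniformly. By \eqref{gy} and \eqref{G},
\[
\Big|Q_t(x,y)-\frac{G_t^x(\tilde w)}{|\det\sigma(x)|}\Big|\lesssim R^{1+\theta}r^{-d-1}\one_{\{|x-y|\le2\kappa R\}}.
\]
The integral of the right-hand side tends to $0$ by the choice of $\gamma$. Finally, $0\le1-\int G_t^x\lesssim\int_{|z|\ge R/r}\varrho_1(z)\dd z\to0$.
\end{proof}

We now estimate the error $F_t(x,y):=(\cL_x-\partial_t)Q_t(x,y)$ in terms of
\begin{align*}
k_t(z)&:=t^{-1}\Big(1\wedge\frac{r+|z|}R\Big)^\beta\varrho_t(z)+\nu_{>R_0}*\varrho_t(z),\\
J_t(x,y)&:=\int_{|h|>R_0}Q_t(x+\sigma(x)h,y)\,\nu(\dd h).
\end{align*}
By Lemma \ref{prop-rho} and \eqref{eps}, $k_t$ satisfies the hypothesis of Lemma \ref{schur}(i), and
\begin{equation}\label{k}
t^{\varepsilon-1}\varrho_t\le k_t\lesssim t^{-1}\varrho_t,\qquad\|k_t\|_1\lesssim t^{\varepsilon-1},\qquad\|k_t\|_\infty\lesssim t^{\varepsilon-1-d/\alpha}.
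\end{equation}

\begin{lem}\label{error}
For $0<t\le1$ and $x,y\in\Rd$,
\begin{equation}\label{F}
|F_t(x,y)|\lesssim k_t(w)\one_{\{|w|\le3R\}}+J_t(x,y).
\end{equation}
Consequently, for $1\le p\le\infty$,
\begin{equation}\label{Fnorm}
\|F_t\|_{p\to\infty}\lesssim t^{\varepsilon-1-d/(\alpha p)},\qquad\|F_t\|_{p\to p}\lesssim t^{\varepsilon-1}+\|J_t\|_{p\to p}.
\end{equation}
\end{lem}

\begin{proof}
Write $G:=G_t^y$, $g:=g_t^y$ and $A:=\sigma(y)^{-1}\sigma(x)$. Replacing $x$ by $x+\sigma(x)h$ changes $w$ into $w-Ah$.

If $|w|>3R$, then $Q$ vanishes near $(t,x)$, so
\[
F_t(x,y)=\int Q_t(x+\sigma(x)h,y)\,n(x,h)\,\nu(\dd h).
\]
The integrand is zero unless $|Ah|>R$, which implies $|h|>R_0$. This gives \eqref{F}.

Now let $|w|\le3R$. Then $|x-y|\lesssim R$ and $\|A-I\|\lesssim R^\theta$. For a function $H$ put
\begin{align*}
\Delta_AH(h)&:=H(w-Ah)-H(w)+\one_{\{|h|\le r\}}Ah\cdot\nabla H(w),\\
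\cD_A^xH&:=\int\Delta_AH(h)\,n(x,h)\,\nu(\dd h)-Aa_r(x)\cdot\nabla H(w).
\end{align*}
Then $\partial_tg(w)=\cD_I^yg$, and $|\det\sigma(y)|\,F_t(x,y)=I_1+I_2+I_3$, where
\[
I_1:=\cD_A^xG-\cD_I^yG,\quad I_2:=\cD_I^yG-\partial_tG(w),\quad I_3:=-\one_{\alpha>1}\sigma(y)^{-1}b(x)\cdot\nabla G(w).
\]
We use Taylor's formula and Lemma \ref{prop-rho}(i) for $|h|\le r$, and Lemma \ref{prop-rho}(ii) for $|h|>r$. This gives
\begin{equation}\label{Delta}
\int|\Delta_IH(h)|\,\nu(\dd h)\lesssim t^{-1}\varrho_t(w),\qquad H\in\{g,G\}.
\end{equation}

To estimate $I_1$, differentiate $\Delta_{I+s(A-I)}G(h)$ in $s\in[0,1]$. By \eqref{G} and \eqref{eps},
\[
|\Delta_AG(h)-\Delta_IG(h)|\lesssim
\begin{cases}
R^\theta r^{-2}|h|^2\varrho_t(w),&|h|\le r,\\
R^{1+\theta}r^{-1}\varrho_t(w-h),&r<|h|\le5\kappa^2R.
\end{cases}
\]
For $|h|>5\kappa^2R$ the difference is zero, since $G(w-Ah)=G(w-h)=0$. Together with \eqref{ar}, \eqref{Delta}, Lemma \ref{prop-rho}(ii) and the H\"older continuity of $n$, we obtain $|I_1|\lesssim t^{\varepsilon-1}\varrho_t(w)\le k_t(w)$. The same bound for $I_3$ follows from \eqref{G} and \eqref{eps}.

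By \eqref{ar}, \eqref{Delta} and $|\partial_t\zeta(w/R)|\lesssim t^{-1}$, we have $|I_2|\lesssim t^{-1}\varrho_t(w)$. This is at most $Ck_t(w)$ when $|w|\ge R/2$. When $|w|<R/2$, the functions $G$ and $g$ agree near $(t,w)$, and
\[
|I_2|=\Big|\int(G-g)(w-h)\,n(y,h)\,\nu(\dd h)\Big|\lesssim\nu_{>R/2}*\varrho_t(w)\le k_t(w).
\]
This proves \eqref{F}.

By \eqref{Qnorm}, $\|J_t\|_{p\to\infty}\lesssim R^{-\alpha}t^{-d/(\alpha p)}$. Now \eqref{Fnorm} follows from \eqref{eps}, \eqref{k}, Lemma \ref{schur}(i) and H\"older's inequality.
\end{proof}

The term $\|J_t\|_{p\to p}$ is the only one left to control. We say that $p\in[1,\infty]$ is \emph{admissible} if
\[
\|J_t\|_{p\to p}\lesssim t^{\varepsilon'-1},\qquad0<t\le1,
\]
for some $\varepsilon'\in(0,\varepsilon]$. We have just seen that $p=\infty$ is admissible with $\varepsilon'=\varepsilon$.

Let $\Sigma_m(t):=\{s\in(0,t)^{m+1}:s_0+\dots+s_m=t\}$, with the measure $\dd s=\dd s_1\cdots\dd s_m$. For $0\le a<1$, and for any positive value of $\varepsilon$,
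\begin{equation}\label{dir}
\int_{\Sigma_m(t)}s_0^{-a}\prod_{i=1}^ms_i^{\varepsilon-1}\,\dd s=\frac{\Gamma(1-a)\Gamma(\varepsilon)^m}{\Gamma(1-a+m\varepsilon)}\,t^{m\varepsilon-a}.
\end{equation}
Define
\begin{equation}\label{series}
P_t:=Q_t+\sum_{m=1}^\infty\int_{\Sigma_m(t)}Q_{s_0}F_{s_1}\cdots F_{s_m}\,\dd s,\qquad0<t\le1.
\end{equation}
By \eqref{Qnorm}, \eqref{Fnorm} with $p=\infty$, and \eqref{dir}, the corresponding series of kernels converges absolutely in $L^1(\dd y)$, uniformly in $x$. We call its sum $l(t,x,y)$.

\begin{prop}\label{ident}
\emph{(i)} Every solution to the martingale problem for $\cL$, with any initial law, satisfies $\bE f(X_t)=\bE P_tf(X_0)$ for $0<t\le1$ and bounded Borel $f$.

\emph{(ii)} If $p$ is admissible, then $\|P_t-Q_t\|_{p\to\infty}\lesssim t^{\varepsilon'-d/(\alpha p)}$ for $0<t\le1$.
\end{prop}

\begin{proof}
(i) Let $f\in C_c^\infty(\Rd)$ and $0<\eta<t$. The function $(s,x)\mapsto Q_{t-s}f(x)$ belongs to $C_b^{1,2}([0,t-\eta]\times\Rd)$. The martingale property extends to such functions (see \cite[Theorem 1.1]{Str}), so
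\[
\bE Q_\eta f(X_{t-\eta})=\bE Q_tf(X_0)+\int_0^{t-\eta}\bE F_{t-s}f(X_s)\,\dd s.
\]
The map $s\mapsto\bE f(X_s)$ is Lipschitz. Letting $\eta\to0$ and using Lemma \ref{schur}(ii) and \eqref{Fnorm}, we obtain
\[
\bE f(X_t)=\bE Q_tf(X_0)+\int_0^t\bE F_{t-s}f(X_s)\,\dd s.
\]
Both sides are integrals of $f$ against finite signed measures, so the identity holds for all bounded Borel $f$. We may therefore iterate it. By \eqref{dir}, the remainder after $m$ steps is at most $C^m\|f\|_\infty/\Gamma(1+m\varepsilon)$, which tends to $0$.

(ii) For $s\in\Sigma_m(t)$ choose $j$ with $s_j\ge t/(m+1)$. Estimate the factor with index $j$ from $L^p$ to $L^\infty$, the factors to its right on $L^p$, and those to its left on $L^\infty$. By \eqref{Qnorm} and \eqref{Fnorm},
\[
\|Q_{s_0}F_{s_1}\cdots F_{s_m}\|_{p\to\infty}\le C^{m+1}t^{-d/(\alpha p)}\prod_{i=1}^ms_i^{\varepsilon'-1}.
\]
Now use \eqref{dir} with $\varepsilon'$ and sum over $m$.
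\end{proof}

To find admissible exponents we split $J_t$ according to the length of the jump. For $\omega\in\Sp$ and $L\ge R_0$ let
\[
S_{L,\omega}f(x):=\frac1L\int_0^{2L}Q_tf(x+s\sigma(x)\omega)\,\dd s.
\]
For $f\ge0$ we have $J_tf\le\sum_LL^{-\alpha}\int S_{L,\omega}f\,\mu(\dd\omega)$, where $L$ runs through $R_0,2R_0,4R_0,\dots$. Suppose that for some $\lambda\in[0,\alpha)$, uniformly in $t$, $L$ and $\omega$,
\begin{equation}\label{S}
\|S_{L,\omega}\|_{p\to p}\lesssim(L/r)^\lambda.
\end{equation}
Then $\|J_t\|_{p\to p}\lesssim t^{-1}(r/R)^{\alpha-\lambda}$, so $p$ is admissible.

\begin{lem}\label{tubes}
The bound \eqref{S} holds for every $\lambda>\lambda(p)$. In particular, $p$ is admissible if $\lambda(p)<\alpha$.
\end{lem}

\begin{proof}
Let $f\ge0$ and $U(x):=\int\varrho_t(w)\one_{\{|w|\le3\kappa R\}}f(y)\,\dd y$. By Lemma \ref{schur}(i), \eqref{G} and Lemma \ref{prop-rho}(i),
\begin{equation}\label{U}
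\|U\|_p\lesssim\|f\|_p,\qquad Q_tf(z)\lesssim U(\tilde z)\quad\text{if }|z-\tilde z|\le r.
\end{equation}
Let $\mathcal T$ be the $r$-neighborhood of the segment with midpoint $x$, direction $\sigma(x)\omega$ and length $L':=4\kappa^2L$. Note that $L'\ge r$. We average \eqref{U} over $\tilde z\in B_r(z)$. A given point lies in $B_r(x+s\sigma(x)\omega)$ only for $s$ in an interval of length at most $2\kappa r$. Hence
\[
S_{L,\omega}f(x)\lesssim\frac1{Lr^{d-1}}\int_{\mathcal T}U\lesssim\cN_{r/L'}\big[U(L'\,\cdot)\big](x/L').
\]
Taking $L^p$ norms gives the claim.
\end{proof}

\begin{prop}\label{wp}
The martingale problem for $\cL$ is well posed. Its solutions form a strong Markov family with a transition density, which equals $l(t,x,y)$ for $t\le1$. The estimate \eqref{Lp} holds for every admissible $p$.
\end{prop}

\begin{proof}
Apply Proposition \ref{ident}(i) on successive unit intervals. It shows that the initial law of a solution determines its one-dimensional distributions. By \cite[Theorems 4.4.2 and 4.4.6]{EK}, this gives uniqueness and, once existence is known, the strong Markov property. Proposition \ref{ident} and \eqref{Qnorm} also show that $X_t$ has a density and that, for admissible $p$,
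\begin{equation}\label{kry}
\bE|f(X_t)|\lesssim(t\wedge1)^{-d/(\alpha p)}\|f\|_p,\qquad t>0.
\end{equation}
By duality this is \eqref{Lp}.

If $b$ is continuous, a solution exists by \cite[Theorem 2.2]{Str}. In general, let $b_j$ be mollifications of $b$. The corresponding solutions from $x$ are tight, by \eqref{bump} and Aldous' criterion. Fix $p>1\vee(d/\alpha)$, which is admissible by \eqref{lam} and Lemma \ref{tubes}. By \eqref{kry}, the bound $\bE\int_0^T|f(X_s)|\dd s\le C_T\|f\|_p$ holds uniformly in $j$, and it passes to any limit point. For $f\in C_c^\infty$ we have $\|(b_j-b)\cdot\nabla f\|_p\to0$. So in the martingale identities we may replace $b_j$ and $b$ by one continuous field, with an arbitrarily small error for large $j$, and pass to the limit. The martingale property extends to $f\in C_b^2$ by bounded pointwise approximation.
\end{proof}

\section{Proof of Theorem \ref{T1}}

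Let $\sigma\equiv I$ and assume \eqref{P}. Then $w=y-x$ and $J_t(x,y)\lesssim\nu_{>R_0}*\varrho_t(y-x)\le k_t(y-x)$. Hence $p=1$ is admissible with $\varepsilon'=\varepsilon$, and
\[
|F_t(x,y)|\lesssim k_t(y-x).
\]

\emph{Step 1: upper bounds.} Let $0<s\le t\le1$. Split $k_s$ at the radius $(d+1)t^{1/\alpha}$. For the inner part use Lemma \ref{prop-rho}(i) and $\|k_s\|_1\lesssim s^{\varepsilon-1}$. For the outer part use $k_s\lesssim s^{-1}\varrho_s$ and Lemma \ref{prop-rho}(iv). This gives
\begin{equation}\label{kconv}
k_s*\varrho_t\lesssim(s^{\varepsilon-1}+t^{-1})\varrho_t\lesssim t^{-\varepsilon}s^{\varepsilon-1}\varrho_t.
\end{equation}
We claim that for $s\in\Sigma_m(t)$,
\begin{equation}\label{chain}
\varrho_{s_0}*k_{s_1}*\dots*k_{s_m}\le C^{m+1}\varrho_t\prod_{i=1}^m\big(t^{-\varepsilon}s_i^{\varepsilon-1}\big).
\end{equation}
Choose $j$ with $s_j\ge t/(m+1)$. By Lemma \ref{prop-rho}(i) and \eqref{k},
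\[
\varrho_{s_j}\le C^{m+1}\varrho_t,\qquad k_{s_j}\le C^{m+1}t^{-\varepsilon}s_j^{\varepsilon-1}\varrho_t.
\]
Since convolution is commutative, we can start from the factor with index $j$. We then absorb the others one at a time, using \eqref{kconv} and Lemma \ref{prop-rho}(iv). This proves \eqref{chain}.

Now \eqref{series}, \eqref{G} and \eqref{dir} with $a=0$ give $l(t,x,y)\lesssim\varrho_t(y-x)$ for $t\le1$, and the series converges locally uniformly.

Each term of the series is continuous. To see this, substitute $s_i=tu_i$ with $u\in\Sigma_m(1)$. The integrand
\[
Q_{tu_0}(x,z_1)F_{tu_1}(z_1,z_2)\cdots F_{tu_m}(z_m,y)
\]
is continuous in $(t,x,y)$. For fixed $u$, dominated convergence in $z_1,\dots,z_m$ applies by \eqref{k} and Lemma \ref{prop-rho}(i). It then applies in $u$ by \eqref{chain}.

If $\alpha>1$, we repeat the argument with $\nabla_xQ_{s_0}$ in place of $Q_{s_0}$ and with $a=1/\alpha$ in \eqref{dir}. We obtain a continuous function bounded by $Ct^{-1/\alpha}\varrho_t(y-x)$. Integration along segments shows that it equals $\nabla_xl$.

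Continuity and both upper bounds extend to $t\le T$ by the Chapman--Kolmogorov equation and Lemma \ref{prop-rho}(i), (iv). By continuity, that equation holds at every point.

\emph{Step 2: lower bound near the diagonal.} Proposition \ref{ident}(ii) with $p=1$ gives $|l(t,x,y)-Q_t(x,y)|\lesssim t^{\varepsilon-d/\alpha}$. Also $Q_t(x,y)=g_t^y(y-x)$ for $|x-y|\le R$. So by Proposition \ref{levy}, for every $M$ there are $c_M,t_M>0$ with
\begin{equation}\label{near}
l(t,x,y)\ge c_Mt^{-d/\alpha}\qquad\text{if }|x-y|\le Mt^{1/\alpha},\ t\le t_M.
\end{equation}

\emph{Step 3: lower bound.} Let $t\le c_0$, $\rho:=(t/c_0)^{1/\alpha}$ and $\rho':=3\kappa\rho$. For $f\ge0$,
\[
P_tf(x)\gtrsim\int f_{[\rho']}(x+h)\,\pi_t(\dd h).
\]
Indeed, the first inequality of Lemma \ref{jump} controls the part $|h|\le2\kappa\rho$. The second controls the rest, because $\pi_t\le t\nu$. Iterating $d$ times gives
\[
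\bE^xf(X_{dt})\gtrsim\int f_{[d\rho']}(x+h)\,\pi_t^{*d}(\dd h).
\]
Take $f=l(t,\cdot,y)$ and use \eqref{near} with $M=1+3\kappa d\,c_0^{-1/\alpha}$. For small $t$ we get $f_{[d\rho']}(x+h)\gtrsim t^{-d/\alpha}$ whenever $h\in B_{t^{1/\alpha}}(y-x)$. Thus
\[
l((d+1)t,x,y)\gtrsim\varrho_t(y-x)\gtrsim\varrho_{(d+1)t}(y-x),
\]
which is the lower bound for small times. Finally, Lemma \ref{prop-rho}(i) gives $\varrho_t^{*N}\ge c_N\varrho_{Nt}$ for every $N$. So the Chapman--Kolmogorov equation extends the bound to $t\le T$. \qed

\section{Proofs of Theorems \ref{T2} and \ref{T3}}

\subsection{The upper bounds}

Theorem \ref{T2}(i) follows from Lemma \ref{tubes} and Proposition \ref{wp}.

\begin{proof}[Proof of Theorem \ref{T3}\emph{(i)}]
Put $p_*:=d/(1+\alpha)$. If $p_*<1$, then $\lambda(p)\le d-1<\alpha$ for all $p\ge1$. If $p_*\ge1$ and \eqref{nik} holds at $p_*$, then $\lambda(p_*)=\alpha$, and \eqref{lam} gives $\lambda(p)<\alpha$ for $p>p_*$. The condition $\alpha\ge(d-2)/(d+2)$ means $p_*\le(d+2)/2$. So the first case follows from the theorems of C\'ordoba and Wolff and from Theorem \ref{T2}(i).

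Now let $\sigma$ be smooth and constant outside a compact set. Constants may depend on $\sigma$. We show that \eqref{S} holds for every $p>d$ and every $\lambda>0$. By Lemma \ref{tubes} it also holds for $p=1$ and $\lambda>d-1$. Riesz--Thorin interpolation then gives \eqref{S} for $1\le p\le d$ and $\lambda>d/p-1$. Hence every $p>p_*$ is admissible, and Proposition \ref{wp} applies.

So let $p>d$, $f\ge0$ and $V:=\sigma\omega$. If $L\le L_0$ for a small constant $L_0$, the maps $x\mapsto x+sV(x)$, $s\le2L$, are uniformly bi-Lipschitz. Then $\|S_{L,\omega}\|_{p\to p}\lesssim1$ by \eqref{Qnorm}. For any $L$, the region where $V$ is constant is handled in the same way. It remains to treat $L>L_0$ and $x$ in a fixed bounded set.

Fix an integer $m\ge1$ and cover this set by at most $C\ell^{-d}$ cubes $K$ of side $\ell:=c\,(r/L)^{1/m}$, with $c$ small. On each $K$ some coordinate of $V$, say $V_1$, is bounded away from zero. Let $\Psi$ be the Taylor polynomial of degree $m-1$ of $V'/V_1$ at the center of $K$. If $c$ is small enough, then $2\kappa L\,|V'/V_1-\Psi|\le r$ on $K$. By \eqref{U},
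\[
S_{L,\omega}f(x)\lesssim\frac1L\int_{|s|\le2\kappa L}U\big(x_1+s,\,x'+s\Psi(x)\big)\,\dd s,\qquad x\in K.
\]
For fixed $x_1$ and $s$, the polynomial map $x'\mapsto x'+s\Psi(x)$ has the Jacobian
\[
D(x,s)=\prod_{i=1}^{d-1}(1+sz_i),
\]
where the $z_i\in\mathbb C$ are the eigenvalues of $\nabla_{x'}\Psi(x)$. Since $(d-1)/(p-1)<1$, the mean of $|1+sz|^{-(d-1)/(p-1)}$ over $|s|\le2\kappa L$ is bounded uniformly in $z\in\mathbb C$ and $L$. By H\"older's inequality, the mean of $|D(x,s)|^{-1/(p-1)}$ is bounded too. A second use of H\"older's inequality gives
\[
S_{L,\omega}f(x)^p\lesssim\frac1L\int_{|s|\le2\kappa L}U\big(x_1+s,\,x'+s\Psi(x)\big)^p\,|D(x,s)|\,\dd s.
\]
By B\'ezout's theorem, a point has at most $m^{d-1}$ preimages $x'$ at which $D\ne0$. The area formula in $x'$ therefore gives $\int_K(S_{L,\omega}f)^p\lesssim\|U\|_p^p\lesssim\|f\|_p^p$. Summing over $K$, we obtain \eqref{S} with $\lambda=d/(mp)$. As $m$ is arbitrary, the proof is complete.
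\end{proof}

\subsection{The counterexamples}

From now on $\mu$ is cylindrical, $n\equiv1$, $b\equiv0$ and
\[
\sigma(x)h:=h+h_1\,(0,v(x)),
\]
where $v:\Rd\to\R^{d-1}$ is H\"older continuous and $|v|\le1$. Thus a jump of $Z^1$ moves $X$ in the direction $(1,v(X))$. We have $\det\sigma=1$ and $\|\sigma^{\pm1}\|\le2$.

\begin{lem}\label{reach}
There are $c_1,\Lambda>0$, depending only on $d$ and $\alpha$, with the following properties. The other constants may depend on $v$.

\emph{(i)} For all small $\rho$, all $x\in\Rd$ and all Borel sets $E\subset B_{3\rho}(x)$,
\[
\bP^x(X_{\rho^\alpha}\in E)\ge c_1\rho^{-d}|E|-C\rho^{\alpha\varepsilon}.
\]

\emph{(ii)} For every $t>0$ there is $c_t>0$ such that $\bP^0(X_s\in B_\eta)\ge c_t\eta^\Lambda$ for all $s\in[t/2,t]$ and $0<\eta\le1$.
\end{lem}

\begin{proof}
Let $c_1$ be the minimum over $\{|w|\le6\}$ of the density of $Z_1$. For small $\rho$ and $|x-y|\le3\rho$ the cut-off is inactive, so $Q_{\rho^\alpha}(x,y)\ge c_1\rho^{-d}$. Now (i) follows from Proposition \ref{ident}(ii) with $p=\infty$.

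Define $\Lambda$ by $2^{-\Lambda}=c_1|B_1|/2$. By (i) there is $\rho_*\in(0,1]$ such that
\begin{equation}\label{step}
\bP^x(X_{\rho^\alpha}\in B_\rho)\ge2^{-\Lambda},\qquad x\in B_{2\rho},\ \rho\le\rho_*.
\end{equation}
Decrease $\rho_*$ so that $\sum_{i\ge1}(2^{-i}\rho_*)^\alpha\le t/4$. It suffices to consider $\eta=2^{-N}\rho_*$. At the end of $[0,s]$ we use \eqref{step} with $\rho=2^{-i}\rho_*$ for $i=1,\dots,N$. We divide the remaining initial interval into $\lceil t\rho_*^{-\alpha}\rceil$ equal parts and use \eqref{step} on each of them. The Markov property gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}\emph{(ii)}]
We use the focusing mechanism behind the unbounded densities of \cite{KRS,KKS}. Choose $v\in C_c^\infty$ with $v(x)=-x'/(1-x_1)$ on $B_{1/4}$. For $z\in B_{1/4}$, the line $s\mapsto z+s\sigma(z)e_1$ passes through $e_1$ at $s=1-z_1$. Apply Lemma \ref{reach}(ii) with $\eta=1/8$ at the time $t-c_0\rho^\alpha$, and then Lemma \ref{jump} with $f=\one_{B_{2\rho}(e_1)}$. For small $\rho$ we obtain
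\[
\bP^0\big(X_t\in B_{2\rho}(e_1)\big)\ge c_t\,\rho^{1+\alpha}.
\]
If $l(t,0,\cdot)$ were in $L_{\mathrm{loc}}^{d/(d-1-\alpha)}$, the left-hand side would be $o(\rho^{1+\alpha})$ by H\"older's inequality.
\end{proof}

For Theorem \ref{T2}(ii) we replace the focal point by a function of small norm that has a large line integral from every point of a grid. Let $K:=[-\frac12,\frac12]^d$.

\begin{lem}\label{config}
Let $0<\lambda<\lambda(p)$. For some arbitrarily small values of $\delta$ there is a bounded continuous $f\ge0$ with $\|f\|_p\le\delta^\lambda$ and the following property. For each $z\in\delta\mathbb Z^d\cap K$ there is $u_z\in[-1,1]^{d-1}$ such that
\[
\int_{\delta<|s|<1}f_{[2\delta]}\big(z+s(1,u_z)\big)\,\dd s\ge1.
\]
\end{lem}

\begin{proof}
Fix $\lambda'\in(\lambda,\lambda(p))$. For some arbitrarily small $\delta$ there is $g\ge0$ with $\|g\|_p=1$ and $\|\cN_\delta g\|_p\ge\delta^{-\lambda'}$. For $j=1,2$ put $g^{(j)}:=\delta^{-d}g*\one_{B_{4dj\delta}}$, and let
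\[
\cM g(x):=\sup_{u\in[-1,1]^{d-1}}\int_{\delta<|s|<1}g^{(1)}\big(x+s(1,u)\big)\,\dd s.
\]
Suppose that the first coordinate of $e\in\Sp$ has the largest modulus. Then $e$ is parallel to some $(1,u)$ with $u\in[-1,1]^{d-1}$. Each point of $T_\delta(x,e)$ lies in $B_{4d\delta}(x+s(1,u))$ for a subset of $\{\delta<|s|<1\}$ of measure at least $\delta$. So the average of $g$ over $T_\delta(x,e)$ is at most $C\cM g(x)$. After permuting the coordinates we may therefore assume that $\|\cM g\|_p\gtrsim\delta^{-\lambda'}$.

The values of $\cM g$ on a unit cube depend only on $g$ in a bounded neighborhood of that cube. By the pigeonhole principle we may restrict, translate and normalize $g$ so that
\[
\|g\|_p=1,\qquad\|\cM g\|_{L^p(K)}\gtrsim\delta^{-\lambda'}.
\]
Since $\cM g\lesssim\delta^{-d}$, there is a dyadic level $a\ge1$ such that $E:=\{x\in K:\cM g(x)>a\}$ satisfies
\[
a^p|E|\gtrsim\delta^{-\lambda'p}/\log(1/\delta).
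\]
If $y$ is uniformly distributed in $[-1,1]^d$, a given $z\in K$ lies in $E+y$ with probability $2^{-d}|E|$. Taking independent translates and using a union bound, we find $y_1,\dots,y_N$ with $N\lesssim|E|^{-1}\log(1/\delta)$ such that the sets $E+y_i$ cover $\delta\mathbb Z^d\cap K$.

Put $f:=a^{-1}\max_ig^{(2)}(\cdot-y_i)$. Then $f_{[2\delta]}\ge a^{-1}g^{(1)}(\cdot-y_i)$ for every $i$, which provides the vectors $u_z$. Finally,
\[
\|f\|_p^p\lesssim Na^{-p}\lesssim\delta^{\lambda'p}\log^2(1/\delta),
\]
so $\|f\|_p\le\delta^\lambda$ when $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}\emph{(ii)}]
Fix $\lambda\in(\alpha,\lambda(p))$. Recall that $\Lambda$ depends only on $d$ and $\alpha$. Choose $\theta\in(0,1/2)$ so small that
\begin{equation}\label{theta}
(\Lambda+\alpha)\frac\theta{1-\theta}<\lambda-\alpha.
\end{equation}

\emph{Step 1: the coefficient.} Take $\delta$, $f$ and $(u_z)$ from Lemma \ref{config}. Let $\varphi\in C_c^\infty(B_{1/2})$ satisfy $0\le\varphi\le1$ and $\varphi=1$ on $B_{1/4}$. Put
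\[
u(x):=\sum_z\varphi\Big(\frac{x-z}\delta\Big)u_z,
\]
where $z$ runs through $\delta\mathbb Z^d\cap K$. Then $|u|\lesssim1$, $|\nabla u|\lesssim\delta^{-1}$, and
\begin{equation}\label{line}
\int_{\delta<|s|<1}f_{[\delta]}\big(x+s(1,u(x))\big)\,\dd s\ge1,\qquad x\in\bigcup_zB_{\delta/4}(z).
\end{equation}
We now flatten this configuration. Let
\[
\eta:=\delta^{\theta/(1-\theta)},\qquad\Theta(x):=(x_1,\eta x')+2\eta e_2,
\]
and
\[
v^\delta:=\eta\,u\circ\Theta^{-1},\qquad f^\delta:=f\circ\Theta^{-1}.
\]
Then $|v^\delta|\lesssim\eta$ and $|\nabla v^\delta|\lesssim\delta^{-1}$. So the $\theta$-H\"older seminorm of $v^\delta$ is at most $C\eta^{1-\theta}\delta^{-\theta}=C$. The support of $v^\delta$ lies in a fixed bounded set and in $\{\eta\le x_2\le3\eta\}$.

Choose a sequence of such values $\delta_j\to0$ with $\eta_1$ small and $\eta_{j+1}\le\eta_j/4$. The functions $v^{\delta_j}$ have disjoint supports. Hence $v:=\sum_jv^{\delta_j}$ is $\theta$-H\"older continuous, has compact support, and satisfies $|v|\le1$. This defines $\sigma$.

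\emph{Step 2: the lower bound.} Fix $t>0$ and let $\delta=\delta_j$ with $j$ large. Constants may depend on $t$ and $v$, but not on $j$. Put
\[
E:=B_{\eta/2}(2\eta e_2)\cap\Theta\Big(\bigcup_zB_{\delta/8}(z)\Big),\qquad\rho:=\frac{\eta\delta}{8\kappa}.
\]
The set $\Theta^{-1}(B_{\eta/2}(2\eta e_2))$ is an ellipsoid in $K$ with smallest semi-axis $\eta/2$. Since $\delta/\eta\to0$, the balls $B_{\delta/8}(z)$ fill a fixed proportion of it. Hence $|E|\gtrsim\eta^d$. Apply Lemma \ref{reach}(ii) at the time $t-c_0\rho^\alpha-(2\eta)^\alpha$, and then Lemma \ref{reach}(i) with the radius $2\eta$. This gives
\[
\bP^0\big(X_{t-c_0\rho^\alpha}\in E\big)\gtrsim\eta^\Lambda.
\]

Let $x\in E$ and $y\in B_\rho(x)$. Then $\tilde y:=\Theta^{-1}(y)$ lies in one of the balls $B_{\delta/4}(z)$, and
\[
y+s\sigma(y)e_1=\Theta\big(\tilde y+s(1,u(\tilde y))\big),\qquad s\in\R.
\]
Moreover $(f^\delta)_{[\rho]}\circ\Theta\ge f_{[\delta]}$ and $2\kappa\rho\le\delta$. So \eqref{line} yields
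\[
\int_{|h|>2\kappa\rho}(f^\delta)_{[\rho]}(y+\sigma(y)h)\,\nu(\dd h)\ge1.
\]
By Lemma \ref{jump} and the Markov property,
\[
\int l(t,0,y)f^\delta(y)\,\dd y\gtrsim\eta^\Lambda\rho^\alpha\gtrsim\eta^{\Lambda+\alpha}\delta^\alpha.
\]
On the other hand $\|f^\delta\|_p\le\|f\|_p\le\delta^\lambda$. Therefore $\|l(t,0,\cdot)\|_{p'}\gtrsim\eta^{\Lambda+\alpha}\delta^{\alpha-\lambda}$. By \eqref{theta}, the right-hand side tends to infinity as $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}\emph{(iii)}]
Assume (a). Then \eqref{nik} holds on $[1,d]$, and the first paragraph of the proof of part (i) gives (b). Taking $p=d$ in (b) gives (c). If (c) holds, then Theorem \ref{T2}(ii) shows that $\lambda(d)\le\alpha$ for every $\alpha\in(0,2)$. Hence $\lambda(d)=0$, which is (a).
\end{proof}

\end{document}
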